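# The optimal rate of coarse approximation of convex bodies by polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, how well an arbitrary convex body in $\mathbb R^n$ can be approximated in Banach–Mazur distance by a polytope with $N$ vertices or $N$ facets, when the center may be chosen freely. For $2n\le N\le e^n$ the worst-case distance is of order $n/\log N$. More precisely, it is of order $n/\log(N-n)$ as soon as $N-n\ge\log^5n$. The lower bound settles a problem left open by Huang and by Huang and Rudelson. The upper bound improves the known one when $N=n^{1+o(1)}$. We also show that linear, semidefinite and general semialgebraic lifts do not improve the rate $n/\log N$, and we find the double-exponential order of the covering numbers of the non-symmetric Banach–Mazur compactum.

## 1. Introduction

For convex bodies $K,L\subset\mathbb R^n$, the Banach–Mazur distance $d_{BM}(K,L)$ is the least $R\ge1$ such that
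$$z+K/R\subset L'\subset K$$
for some vector $z$ and some affine image $L'$ of $L$. Put
$$\rho_v(n,N)=\sup_K\ \inf\{d_{BM}(K,P): P\text{ a polytope with at most }N\text{ vertices}\},$$
and define $\rho_f(n,N)$ in the same way with facets. Throughout, $n\ge2$. The letters $c,C$ denote positive absolute constants whose values may change, and $\asymp$ means equality up to such constants.

### Previous results

For centrally symmetric bodies the answer is $\sqrt{n/\log N}$ up to logarithmic factors. The upper bound is due to Barvinok [Ba]. The lower bound $c\sqrt{n/\log(N/n)}$, for $N\ge2n$, holds for the Euclidean ball. It is due to Bárány–Füredi, Bourgain–Lindenstrauss–Milman, Carl–Pajor and Gluskin (see [H] for references).

For general bodies the best upper bound was
$$\rho_v(n,N),\ \rho_f(n,N)\le \frac{Cn}{\log(N/n)}\qquad(2n\le N\le e^n).\tag{1}$$
It is due to Szarek [Sz]; see Brazitikos–Chasapis–Hioni [BCH] and Naszódi [Na] for random constructions. In [HR] this bound is quoted with $\log N$ in the denominator. The two forms are equivalent for $N\ge n^{1+\varepsilon}$, but (1) gives only $O(n)$ when $N=O(n)$.

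Lower bounds beyond the symmetric rate were known in this range only for prescribed centers. Huang [H] proved that, about the center of the John ellipsoid, polynomially many facets cannot always give ratio $o(n)$. Huang and Rudelson [HR] proved the lower bound $cn/\log N$, for $Cn^2\le N\le e^{cn}$, when the center lies on the segment joining the barycenter and the Santaló point.

They left two possibilities open: either $n/\log N$ is optimal for every center, or some unknown center does better. As they note, it was not even known whether polynomially many vertices always give distance $O(n^{1-a})$ for some $a>0$.

### New results

**Theorem 1.** *Let $1\le r\le e^n$, and let $\rho$ be either $\rho_v(n,n+r)$ or $\rho_f(n,n+r)$. Then*
$$\frac{cn}{\log(1+r)}\ \le\ \rho\ \le\ \frac{Cn}{\log(2+r/\log^4n)}.$$
*Moreover, $\rho\ge cn$ if $r\le c\log n$. In particular, $\rho\asymp n/\log(1+r)$ for $r\ge\log^5n$, and*
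$$\rho_v(n,N)\asymp\rho_f(n,N)\asymp\frac n{\log N}\qquad(2n\le N\le e^n).$$

So no choice of center improves on $n/\log N$. The extremal body is explicit: it is a join of Euclidean balls. On the other hand, (1) is not sharp for nearly linear $N$. In the worst case, $n+n^{0.01}$ vertices do as well as $n^{100}$, up to a constant factor. The order remains undetermined only in the window $c\log n<r<\log^5n$, where our bounds differ by a factor $O(\log\log n)$.

Barvinok and Veomett [BV] asked how much is gained by allowing projections of polytopes with few facets. Litvak, Rudelson and Tomczak-Jaegermann [LRT] proved the lower bound $c\sqrt{n/\log(2N\log(2N)/n)}$ for projections of sections of an $N$-dimensional simplex. We obtain the sharp bound for general bodies, and for a much larger class of approximating sets.

Say that $L\subset\mathbb R^n$ has *description size at most $N$* if it is the coordinate projection of a subset of $\mathbb R^{n+N}$ defined by polynomial equations of degree at most two. The number of equations and their real coefficients are unrestricted. This notion is affinely invariant. For example:

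- A set with a *linear lift of size $N$*, that is, an affine image of an affine section of $\mathbb R_+^N$, has description size at most $N$. To see this, write each coordinate as a square.
- A set with a *semidefinite lift of size $N$*, defined likewise using positive semidefinite $N\times N$ matrices, has description size at most $N^2$. Here write each matrix as $ZZ^T$.

**Theorem 2.** *For every $N\ge n$ there is a convex body $K\subset\mathbb R^n$ such that*
$$d_{BM}(K,L)\ge cn/\log N$$
*for every convex body $L$ of description size at most $N$. Consequently, for $2n\le N\le e^n$, the worst-case distance to bodies with a linear lift, a semidefinite lift, or a description of size at most $N$ is in each case of order $n/\log N$.*

Finally, let $\mathcal N_n(R)$ be the least size of a family of convex bodies such that every convex body in $\mathbb R^n$ is within distance $R$ of a member of the family.

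**Theorem 3.** *For $2\le R\le cn/\log n$, we have $\log\log\mathcal N_n(R)\asymp n/R$.*

The new part is the lower bound; the upper bound essentially follows from (1). The separated families of symmetric bodies in [LRT] (see also [Pi]) give the lower bound $cn/R^2$.

## 2. Joins

Put $d=n+1$. Given an integer $2\le k\le n$, set
$$\kappa=k+1,\qquad m=\lfloor d/\kappa\rfloor,\qquad\text{so that } m+1>d/\kappa .$$
Write points of $\mathbb R^d=(\mathbb R\times\mathbb R^k)^m\times\mathbb R^{d-m\kappa}$ as $((t_j,y_j)_{j\le m},s)$, and call $(t_j,y_j)$ the $j$-th block. Let $H$ be the hyperplane $\sum t_j+\sum s_i=1$. For an origin-symmetric convex body $B\subset\mathbb R^k$, define
$$J(B)=\{((t_j,y_j)_j,s)\in H:\ t_j\ge0,\ y_j\in t_jB,\ s_i\ge0\}.$$
This is an $n$-dimensional convex body, the join of $m$ copies of $B$ and $d-m\kappa$ points.

Wherever the center is placed, it gives little weight to one of the copies of $B$. Hence a coarse approximation of $J(B)$ yields a constant-factor approximation of $B$.

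**Lemma 4.** *Let $B,B'\subset\mathbb R^k$ be origin-symmetric convex bodies, and suppose that*
$$z+\vartheta J(B)\subset L\subset J(B'),\qquad \vartheta\ge\tfrac1{m+1}.$$
*Then $B\subset2B'$, and there is an affine map $A:\mathbb R^k\to H$ with $B\subset A^{-1}(L)\subset4B'$.*

*Proof.* Write $z=((t_j,y_j)_j,s)$. Then $\sum t_j+\sum s_i=1-\vartheta$. Also $s_i\ge0$, because $J(B)$ has points whose last $d-m\kappa$ coordinates vanish. So some $j$ has $t_j\le(1-\vartheta)/m\le\vartheta$.

Let $A(y)=z+\vartheta\,\iota(1,y)$, where $\iota$ is the inclusion of the $j$-th block. Then $A(B)\subset L$. If $A(y)\in L$, then
$$y_j+\vartheta y\in(t_j+\vartheta)B'\subset2\vartheta B'.$$
Thus $B\subset A^{-1}(L)\subset b+2B'$ with $b=-y_j/\vartheta$. It follows that $B=(B-B)/2\subset2B'$. Since $0\in B$, we also have $b\in2B'$. ∎

This already gives the main lower bound for facets. Suppose a polytope with $N$ facets is within distance $m+1$ of $J(B_2^k)$. Then it has a $k$-dimensional section within distance $4$ of a ball, which forces $N\ge e^{ck}$. Taking $k=\lceil C\log N\rceil$ gives $\rho_f(n,N)\ge cn/\log N$.

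To treat vertices as well, and to replace $N$ by $N-n$, we pass to cones.

## 3. A self-dual formulation

Let $\Gamma\subset\mathbb R^d$ be a proper cone, meaning that it is closed, convex, pointed and has nonempty interior. Let $\Gamma^*$ be the cone of linear functionals that are nonnegative on $\Gamma$. For $x\in\Gamma$ and $u\in\Gamma^*$, call a polyhedral cone $Q$ an *$(x,u)$-approximant* of $\Gamma$ if
$$\Phi\Gamma\subset Q\subset\Gamma,\qquad\text{where }\Phi a=a+u(a)x.$$
Its *cost* is $u(x)$. Since $\det\Phi=1+u(x)\ge1$, the cone $Q$ is proper. Replacing $(x,u)$ by $(tx,u/t)$ with $t>0$ changes nothing. We use three facts.

**(A) Bases.** Let $u\in\operatorname{int}\Gamma^*$ and $K=\{a\in\Gamma:u(a)=1\}$. Then $K$ is within distance $R$ of a polytope with at most $N$ vertices (facets) if and only if, for some $x\in\Gamma$, there is an $(x,u)$-approximant of cost at most $R-1$ with at most $N$ extreme rays (facets).

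Indeed, suppose $z+K/R\subset P\subset K$, and put $x=Rz$. Then $u(x)=R-1$. If $R>1$, the fixed point $x/(R-1)$ of the homothety lies in $K$, and if $R=1$ then $x=0$. So $x\in\Gamma$. As $\Phi K=R(z+K/R)$, the cone over $P$ is an approximant. For the converse, intersect $Q$ with $\{u=1\}$.

**(B) Duality.** If $Q$ is an $(x,u)$-approximant of $\Gamma$, then $\Phi^*Q^*$ is a $(u,x)$-approximant of $\Gamma^*$. This holds because $\Phi^*f=f+f(x)u$ and $\Gamma^*\subset Q^*\subset(\Phi^*)^{-1}\Gamma^*$. The cost is unchanged, and the numbers of extreme rays and facets are exchanged.

**(C) Monotonicity.** If $u'-u\in\Gamma^*$, then adding the generator $x$ to $Q$ gives an $(x,u')$-approximant. If $x'-x\in\Gamma$, then adding the generator $x'-x$ gives an $(x',u)$-approximant.

## 4. The lower bounds in Theorem 1

Let $\Lambda=\{(t,y)\in\mathbb R\times\mathbb R^k:|y|\le t\}$ be the Lorentz cone. Its base $\{u=1\}$ is an ellipsoid for every $u\in\operatorname{int}\Lambda^*$.

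**Lemma 5.** *If $\Lambda$ has an approximant of cost less than $1$ generated by $M$ vectors, then $M+1\ge e^{(k-1)/8}$.*

*Proof.* By (C), after adding one generator we may assume that $u\in\operatorname{int}\Lambda^*$, with cost still less than $1$. Identify the base with $B_2^k$. By (A) we get a polytope $P$ with at most $M+1$ vertices such that $z+\frac12B_2^k\subset P\subset B_2^k$. For a standard Gaussian vector $G$,
$$\tfrac12\,\mathbb E|G|\le\mathbb E\max_{p\in P}\langle p,G\rangle\le\sqrt{2\log(M+1)}.$$
Finally, $(\mathbb E|G|)^2\ge k-1$ because $\operatorname{Var}|G|\le1$. ∎

**Proposition 6.** *Let $P$ be an $n$-dimensional polytope with at most $n+r$ vertices, or with at most $n+r$ facets. Put $R=d_{BM}(J(B_2^k),P)$.*

1. *If $R<m+1$, then $\kappa(\kappa+r)\ge e^{(k-1)/8}$.*
2. *If $k=2$ and $R<1+m/50$, then $6^r\ge m/2$.*

*Proof.* The cone over $J(B_2^k)$ is $\Gamma=\Lambda^m\times\mathbb R_+^{d-m\kappa}$, which is self-dual. By (A) and (B), in both the vertex and the facet case, $\Gamma$ has an $(x,u)$-approximant of cost at most $R-1$ with generators $q_1,\dots,q_N$, where $N\le d+r-1$.

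Define $T:\mathbb R^N\to\mathbb R^d$ by $Tp=\sum p_lq_l$. This map is onto, so $\dim\ker T\le r-1$. Let $\pi_j$ be the projection onto the $j$-th block, and let $x_j,u_j$ be the blocks of $x,u$. The numbers $u_j(x_j)$ are nonnegative, and their sum is at most $R-1$.

*Part 1.* Choose $j$ with $u_j(x_j)<1$. Let $E\subset\mathbb R^d$ be the $j$-th block subspace, and let $X=T^{-1}(\Phi E)$. Then $\dim X\le\kappa+r-1$.

The linear map $\pi_jT:X\to E$ is the sum of the $N$ maps $p\mapsto p_l\,\pi_jq_l$. Apply Carathéodory's theorem for cones in the space of linear maps $X\to E$. It gives a set $S$ with $|S|\le\kappa(\kappa+r-1)$ and numbers $\beta_l\ge0$ such that
$$\pi_jTp=\sum_{l\in S}\beta_l\,p_l\,\pi_jq_l\qquad(p\in X).$$

Let $a\in\Lambda\subset E$. Then $\Phi a=Tp$ for some $p\ge0$, and this $p$ lies in $X$. Hence
$$a+u_j(a)x_j=\pi_j\Phi a\in\operatorname{cone}\{\pi_jq_l:l\in S\}\subset\Lambda.$$
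So $\Lambda$ has an approximant of cost less than $1$ with $|S|$ generators, and Lemma 5 applies.

*Part 2.* By (C), after adding one generator we may assume that $u\in\operatorname{int}\Gamma^*$, that $u(x)<m/50$, and that $\dim\ker T\le r$. Put $\varepsilon=1/25$, and call $j$ *good* if $u_j(x_j)\le\varepsilon$. At least $m/2$ indices are good.

In each block choose linear coordinates $(t,\eta_1,\eta_2)$ in which $u_j=t$ and the cone is $\sqrt{\eta_1^2+\eta_2^2}\le t$. Define linear functionals
$$\phi_i(p)=\sum_lp_l\big(|\eta_1(\pi_iq_l)|-|\eta_2(\pi_iq_l)|\big).$$
For $p\ge0$ we have $|\phi_i(p)|\le t(\pi_iTp)$.

Fix a good $j$. Let $g^1,\dots,g^4$ be the vectors $(1,1,0)$, $(1,-1,0)$, $(1,0,1)$, $(1,0,-1)$ in block $j$. Choose $p^s\ge0$ with $Tp^s=\Phi g^s=g^s+x$, and put
$$w_j=p^1+p^2-p^3-p^4\in\ker T.$$
Then $|\phi_j(w_j)|\le4(1+\varepsilon)$, and $|\phi_i(w_j)|\le4\varepsilon$ for good $i\ne j$.

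For $p=p^1$ or $p^2$, put $\alpha=\sum p_l|\eta_1(\pi_jq_l)|$ and $\beta=\sum p_l|\eta_2(\pi_jq_l)|$. The triangle inequality gives $\alpha\ge1-\varepsilon$ and $\sqrt{\alpha^2+\beta^2}\le1+\varepsilon$, so $\beta\le2\sqrt\varepsilon$. For $p^3,p^4$ the roles of $\alpha$ and $\beta$ are exchanged. Therefore
$$\phi_j(w_j)\ge4(1-\varepsilon-2\sqrt\varepsilon)=2.24.$$

Thus the vectors $(\phi_i(w_j))_{i\text{ good}}$, indexed by good $j$, have sup norm at most $5$ and mutual distances greater than $2$. They lie in a subspace of dimension at most $r$. Comparing volumes shows that there are at most $6^r$ of them. ∎

Now take $k=\lceil C\log(1+r)\rceil$, with $C$ so large that the conclusion of Part 1 fails. If $k\le n$, we get $\rho\ge m+1>d/\kappa$. If $k>n$, then trivially $\rho\ge1>d/\kappa$. This proves $\rho\ge cn/\log(1+r)$.

If $1\le r\le c\log n$ with $c$ small, the conclusion of Part 2 fails. Hence $\rho\ge1+\lfloor d/3\rfloor/50$.

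## 5. The upper bound in Theorem 1

**Proposition 7.** *Let $\tau\ge1$. Every convex body in $\mathbb R^n$ is within distance $1+12(n+1)/\tau$ of a polytope with at most $n+Ce^{11\tau}\log^4n$ vertices. The same holds with facets.*

In the random proof of (1) in [Na], Grünbaum's inequality shows that each relevant cap has measure at least $e^{-C\tau}$. One then samples enough points to hit all these caps, which costs an additional factor $n$, the VC dimension of half-spaces.

We first spend $n+1$ vertices on a carefully chosen simplex. It is then enough to hit the caps up to a margin. If we sample from a measure with a suitable Gaussian factor, this costs only a polylogarithmic factor.

We use the following standard facts.

- **(F1)** Marginals of log-concave functions are log-concave (Prékopa's theorem).
- **(F2)** A real log-concave random variable $Z$ satisfies $\mathbb P(Z\ge\mathbb EZ)\ge1/e$ (Grünbaum's inequality; see [LV]).
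- **(F3)** A nonnegative log-concave random variable satisfies $\mathbb EZ^q\le q!\,(\mathbb EZ)^q$ for integers $q\ge1$ [KPB]. Hence $\mathbb Ee^Z\le2$ if $\mathbb EZ\le1/2$.
- **(F4)** Let $\xi,\xi_1,\dots,\xi_M$ be i.i.d., let $\epsilon_s$ be independent random signs, and let $\varphi:\mathbb R\to\mathbb R$ be $1$-Lipschitz. For a separable family of integrable functions $g$, symmetrization and contraction [BLM, Chapter 11] give
$$\mathbb E\sup_g\Big[\mathbb E\varphi(g(\xi))-\frac1M\sum_s\varphi(g(\xi_s))\Big]\le\frac2M\,\mathbb E\sup_g\sum_s\epsilon_sg(\xi_s).$$

### 5.1 Choosing the simplex

When $U$ is a single point, the next lemma is a version of the Matoušek–Nikolov–Talwar bound for the $\gamma_2$ norm in terms of subdeterminants [MNT], applied to a simplex of maximal volume. General $U$ is needed for facets. There we use the logarithmic Laplace transform (compare [BE]) as a potential, in the spirit of the barrier method of [BSS].

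Put $\ell=\lfloor\log_2d\rfloor+1$ and $\lambda=(201\,\ell^3)^{1/2}$.

**Lemma 8.** *Let $\Gamma\subset\mathbb R^d$ be a proper cone, and let $U\subset\Gamma^*$ be a compact convex set that meets $\operatorname{int}\Gamma^*$. There are a basis $v_1,\dots,v_d\in\Gamma$ with sum $v$, a functional $u\in U$, and a Euclidean norm $|\cdot|$ such that:*

- *(a) $g(v)\le5d$ for all $g\in U$;*
- *(b) $|a|\le u(a)$ for all $a\in\Gamma$;*
- *(c) $\|y\|_\infty\le\lambda|y|$ for all $y$, where coordinates are taken in the basis $(v_l)$.*

*Proof.* **Step 1: the potential.** Let $\psi(y)=\log\mathbb Ee^{g(y)}$, where $g$ is uniformly distributed on $U$ within its affine hull. The function $\psi$ is convex, $\psi(0)=0$, and $\psi(y)\le\psi(y+a)$ for $a\in\Gamma$.

For $g_0\in U$, the set $(g_0+U)/2$ has probability at least $2^{-d}$. Therefore
$$\psi(y)\ge\tfrac12g_0(y)-d\log2\qquad(y\in\Gamma,\ g_0\in U).\tag{2}$$

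Let $u_y$ be the barycenter of the log-concave probability measure on $U$ with density proportional to $e^{g(y)}$. It lies in the relative interior of $U$, hence in $\operatorname{int}\Gamma^*$. Applying (F3) to $g(a)$ under this measure gives
$$\psi(y+a)\le\psi(y)+\log2\qquad\text{if }a\in\Gamma,\ u_y(a)\le\tfrac12.\tag{3}$$

**Step 2: the basis.** Choose $v_1,\dots,v_d\in\Gamma$ to maximize
$$|\det(v_1,\dots,v_d)|\,e^{-\psi(v_1+\dots+v_d)}.$$
The maximum is positive, and it is attained by (2) with $g_0\in\operatorname{int}\Gamma^*$. Comparison with $v_1/2,\dots,v_d/2$ gives
$$\psi(v)\le\psi(v/2)+d\log2\le\tfrac12\psi(v)+d\log2.$$
So $\psi(v)\le2d\log2$, and (2) gives $g(v)\le6d\log2\le5d$ on $U$. This is (a). From now on we use coordinates in the basis $(v_l)$.

**Step 3: low-dimensional approximations.** Fix a probability vector $\omega$ with positive entries, and put $\langle y,y'\rangle_\omega=\sum\omega_ly_ly'_l$. We construct $a_1,\dots,a_d\in\Gamma$ successively. At step $t$, put
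$$E_{t-1}=\operatorname{span}(a_1,\dots,a_{t-1}),\qquad u^t=u_{v+a_1+\dots+a_{t-1}}.$$
In the compact set $\{a\in\Gamma:u^t(a)=1/2\}$, choose $a_t$ at maximal $\omega$-distance $\delta_t$ from $E_{t-1}$. Then $\delta_t>0$, and
$$\operatorname{dist}_\omega(a,E_{t-1})\le2\delta_t\,u^t(a)\qquad(a\in\Gamma).$$

Fix $j\le d$. By (3), $\psi(v+a_1+\dots+a_j)\le\psi(v)+j\log2$. For a $j$-element set $\sigma$ of coordinates, let $D_\sigma$ be the corresponding minor of the matrix $(a_1,\dots,a_j)$. Replace the vectors $v_l$, $l\in\sigma$, by $a_1,\dots,a_j$. The maximality of the basis and the monotonicity of $\psi$ show that $|D_\sigma|\le2^j$. By the Cauchy–Binet formula,
$$\prod_{t\le j}\delta_t^2=\sum_{|\sigma|=j}D_\sigma^2\prod_{l\in\sigma}\omega_l\le\frac{4^j}{j!}\le\Big(\frac{4e}j\Big)^j.$$
So some $t\le j$ has $\delta_t\le2\sqrt{e/j}$. With $g_j=u^t\in U$, we obtain
$$\operatorname{dist}_\omega(a,E_{j-1})\le7j^{-1/2}g_j(a)\qquad(a\in\Gamma).\tag{4}$$

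**Step 4: an ellipsoid for each weight.** Let $e_1,\dots,e_d$ be the $\omega$-orthonormal basis obtained from $a_1,\dots,a_d$ by Gram–Schmidt. Split the indices into dyadic blocks and use (4). For $a\in\Gamma$ this gives
$$\Big(\sum_jj\,\langle a,e_j\rangle_\omega^2\Big)^{1/2}\le\sum_{i=0}^{\ell-1}2^{(i+1)/2}\operatorname{dist}_\omega(a,E_{2^i-1})\le10\,\ell\,\bar u(a),$$
where $\bar u=\ell^{-1}\sum_ig_{2^i}\in U$. Thus the matrix $\Sigma=100\ell^2\sum_jj^{-1}e_je_j^T$ satisfies
$$(a^T\Sigma^{-1}a)^{1/2}\le\bar u(a)\quad(a\in\Gamma),\qquad\sum_l\omega_l\Sigma_{ll}=100\ell^2\sum_{j\le d}\frac1j\le100\ell^3.\tag{5}$$

**Step 5: removing the weight.** Let $\mathcal S$ be the set of positive definite $\Sigma$ for which some $u\in U$ satisfies $(a^T\Sigma^{-1}a)^{1/2}\le u(a)$ on $\Gamma$. For $a\ne0$, the function
$$\Sigma\mapsto(a^T\Sigma^{-1}a)^{-1}=\min\{f^T\Sigma f:f^Ta=1\}$$
is positive and concave. So $(a^T\Sigma^{-1}a)^{1/2}$ is convex in $\Sigma$, and $\mathcal S$ is convex.

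Suppose no member of $\mathcal S$ has all its diagonal entries below $\lambda^2$. Separate the set of diagonals from $(-\infty,\lambda^2)^d$. This gives a probability vector $\omega'$ with $\sum\omega'_l\Sigma_{ll}\ge201\ell^3$ on $\mathcal S$, which contradicts (5) for $\omega_l=(\omega'_l+1/d)/2$.

Hence some $\Sigma\in\mathcal S$ has $\Sigma_{ll}\le\lambda^2$ for all $l$. The norm $|y|=(y^T\Sigma^{-1}y)^{1/2}$ satisfies (b) and (c). ∎

### 5.2 Sampling the remaining generators

**Lemma 9.** *Let $\Gamma$, $(v_l)$, $v$, $u$ and $|\cdot|$ be as in Lemma 8, and let $\tau\ge1$. Suppose that a point $x$ and a linear functional $w$ are such that the probability measure $\nu$ with density proportional to*
$$\mathbf 1_\Gamma(y)\exp\Big(-w(y)-\frac{|y-x|^2}{2\tau}\Big)$$
*has barycenter $x$. Then $x\in\Gamma$, $w\in\Gamma^*$ and $w(x)\le d$. Moreover, $\Gamma$ has an $\big((x+v)/\tau,\ u+w\big)$-approximant with at most $d+Ce^{11\tau}\log^4d$ generators.*

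*Proof.* The barycenter $x$ lies in $\Gamma$. Let $Y\sim\nu$ and $\xi=Y-x$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $|\cdot|$.

**Step 1: properties of $\nu$.** For $b\in\Gamma$ we have $\Gamma+b\subset\Gamma$. A change of variables therefore gives, for every Borel set $A$,
$$\nu(A+b)\ge e^{-w(b)-|b|^2/(2\tau)}\ \mathbb E\big[\mathbf 1_A(Y)\,e^{-\langle\xi,b\rangle/\tau}\big].\tag{6}$$
Take $A=\mathbb R^d$. Jensen's inequality gives $w(b)+|b|^2/(2\tau)\ge0$. Scaling $b$ towards zero shows that $w\in\Gamma^*$.

Put $V(y)=w(y)+|y-x|^2/(2\tau)$. Differentiating $\int_\Gamma e^{-V(ty)}dy=t^{-d}\int_\Gamma e^{-V}$ at $t=1$ gives
$$d=w(x)+\mathbb E|\xi|^2/\tau.$$
So $w(x)\le d$.

By (F1), the function
$$Z(z)=\int_\Gamma e^{-w(y)-|y-z|^2/(2\tau)}\,dy\tag{7}$$
is log-concave. The barycenter condition says exactly that $\nabla Z(x)=0$. Hence $Z(x+\tau\theta)\le Z(x)$ for every $\theta$, that is,
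$$\mathbb Ee^{\langle\xi,\theta\rangle}\le e^{\tau|\theta|^2/2}.\tag{8}$$
In particular, $\mathbb E\langle\xi,\theta\rangle^2\le\tau|\theta|^2$.

**Step 2: caps.** Let $W=\{a\in\Gamma:(u+w)(a)\le1\}$. For $a\in W$ we have $w(a)\le1$ and $|a|\le u(a)\le1$. Given a linear functional $f$, let $h(f)=\max_Wf$, and let $a\in W$ attain this maximum.

The set $A=\{y:f(y-x)\ge0\}$ has $\nu(A)\ge1/e$ by (F2). By Cauchy–Schwarz, $\mathbb E[\langle\xi,a\rangle\mid Y\in A]\le\sqrt{e\tau}$. Apply (6) with $b=\tau a$, and then Jensen's inequality conditionally on $Y\in A$. This gives
$$\mathbb P\big(f(\xi)\ge\tau h(f)\big)=\nu(A+\tau a)\ge e^{-1-3\tau/2-\sqrt{e\tau}}\ge e^{-5\tau}.\tag{9}$$

**Step 3: hitting all caps up to a margin.** Let $\mathcal F=\{f:\sum_l|f(v_l)|=1\}$. For $f\in\mathcal F$ we have $|f(y)|\le\|y\|_\infty$, so $0\le h(f)\le\lambda$ by (c).

Let $\varphi(t)=\min\{1,\max\{0,1+t\}\}$. By (9),
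$$\mathbb E\varphi\big(f(\xi)-\tau h(f)\big)\ge e^{-5\tau}\qquad(f\in\mathcal F).$$

Take independent copies $\xi_s=Y_s-x$ of $\xi$, for $s\le M$. By (c) and (8), each coordinate $X$ of $\sum_s\epsilon_s\xi_s$ satisfies $\mathbb Ee^{tX}\le e^{M\tau\lambda^2t^2/2}$ for all real $t$. Hence
$$\mathbb E\Big\|\sum_s\epsilon_s\xi_s\Big\|_\infty\le\lambda\sqrt{2M\tau\log(2d)}.$$
Now (F4) yields
$$\begin{aligned}\mathbb E\sup_{f\in\mathcal F}\Big[e^{-5\tau}-\frac1M\sum_s\varphi\big(f(\xi_s)-\tau h(f)\big)\Big]&\le\frac2M\Big(\mathbb E\Big\|\sum_s\epsilon_s\xi_s\Big\|_\infty+\tau\lambda\,\mathbb E\Big|\sum_s\epsilon_s\Big|\Big)\\&\le5\tau\lambda\sqrt{\frac{\log(2d)}M}.\end{aligned}$$

Let $M$ be the least integer greater than $25\tau^2e^{10\tau}\lambda^2\log(2d)$. Then $M\le Ce^{11\tau}\log^4d$, and the last bound is less than $e^{-5\tau}$. So there is a sample $Y_1,\dots,Y_M\in\Gamma$ for which the average of $\varphi$ is positive for every $f\in\mathcal F$. For this sample,
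$$\tau h(f)\le\max_sf(\xi_s)+1\qquad(f\in\mathcal F).$$

This inequality between support functions says that
$$\tau W\subset\operatorname{conv}\{\xi_s\}+\sum_l[-v_l,v_l].$$
Adding $x+v$ gives
$$\tau W+x+v\subset\operatorname{conv}\{Y_s\}+\sum_l[0,2v_l].$$
Let $Q\subset\Gamma$ be the cone generated by the $Y_s$ and the $v_l$. By homogeneity, $a+(u+w)(a)\,(x+v)/\tau\in Q$ for every $a\in\Gamma$. ∎

### 5.3 Proof of Proposition 7

*Vertices.* Write $K=\{a\in\Gamma:u(a)=1\}$ with $u\in\operatorname{int}\Gamma^*$. Apply Lemma 8 with $U=\{u\}$, and take $w=u$.

The function $Z$ in (7) is the convolution of an integrable function with a Gaussian. It is positive and tends to zero at infinity, so it attains its maximum at some point $x$. There $\nabla Z(x)=0$, which is the hypothesis of Lemma 9.

We obtain a $(2(x+v)/\tau,\ u)$-approximant. Its cost is at most $2(d+5d)/\tau=12d/\tau$. Now apply (A).

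*Facets.* This time write $K=\{g\in\Gamma^*:g(x)=d\}$, where $\Gamma$ is a proper cone and $x\in\operatorname{int}\Gamma$. Apply Lemma 8 with $U=K$. Then $u(x)=d$, and (a) says that $5x-v\in\Gamma$.

Choose $w$ to minimize
$$\int_\Gamma e^{-w(y-x)-|y-x|^2/(2\tau)}\,dy.$$
This function of $w$ is smooth. It tends to infinity with $w$ because $x$ is an interior point of $\Gamma$, so a minimizer exists. The vanishing of the gradient there is the hypothesis of Lemma 9.

Add the generator $5x-v$ to the resulting approximant. By (C), we get a $(6x/\tau,\ u+w)$-approximant of $\Gamma$, of cost at most $12d/\tau$. By (B) and rescaling, $\Gamma^*$ has a $\big(6d(u+w)/\tau,\ x/d\big)$-approximant of the same cost, with at most $d+1+Ce^{11\tau}\log^4d$ facets. Now apply (A) to the base $K$ of $\Gamma^*$. ∎

### 5.4 End of the proof of Theorem 1

Let $C_0\ge1$ be the constant in Proposition 7. If $r/\log^4n$ exceeds a sufficiently large constant, take
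$$\tau=\tfrac1{11}\log\frac r{C_0\log^4n}.$$
Then $\tau\ge1$ and $\tau\asymp\log(2+r/\log^4n)$. Also $\tau\le Cn$, since $r\le e^n$. Proposition 7 gives the required bound.

Otherwise it suffices to show that $\rho\le n+2$. This is classical. With respect to an inscribed simplex of maximal volume, all barycentric coordinates of points of $K$ are at least $-1$. So $K$ lies in a homothetic copy of that simplex with ratio $n+2$. ∎

## 6. Proofs of Theorems 2 and 3

Let $M=\lfloor e^{k/100}\rfloor$. By Hoeffding's inequality for random sign vectors, there are unit vectors $\theta_1,\dots,\theta_M\in\mathbb R^k$ with $|\langle\theta_i,\theta_j\rangle|\le1/5$ for $i\ne j$. For $\sigma\subset\{1,\dots,M\}$, put
$$B_\sigma=\operatorname{conv}\big(\tfrac15B_2^k\cup\{\pm\theta_i:i\in\sigma\}\big).$$
If $i\notin\sigma$, then $\langle\cdot,\theta_i\rangle\le1/5$ on $B_\sigma$. Thus
$$\theta_i\in B_\sigma\ \text{ for }i\in\sigma,\qquad\theta_i\notin4B_\sigma\ \text{ for }i\notin\sigma.\tag{10}$$

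### Proof of Theorem 2

Let $k\le n\le N$. Let $\mathcal D$ be the family of all sets
$$\{y\in\mathbb R^k:\ p(y,z)=0\text{ for some }z\in\mathbb R^N\},\qquad\deg p\le4.$$
We claim that if $\mathcal D$ cuts out every subset of an $M$-point set, then $M\le N^{C_1}$ for an absolute constant $C_1$. The argument is that of Goldberg and Jerrum [GJ]. It uses two results from real algebraic geometry.

- A coordinate projection of the real zero set of a polynomial of degree at most $5$ in $D\ge2$ variables is a Boolean combination of sign conditions on at most $S$ polynomials of degree at most $S$, where $\log S\le D^C$ [Re].
- A list of $t$ polynomials of degree at most $S$ in $q$ variables realizes at most $(CtS)^q$ sign vectors in $\{-,0,+\}^t$ [Wa, PR].

Regard the $q\le N^C$ coefficients of $p$ as additional variables. Then $p(y,z)$ has total degree at most $5$. Eliminate $z$ by the first result, with $\log S\le N^C$. Substituting the $M$ points for $y$ gives at most $MS$ polynomials in the coefficients, and their signs determine which subset is cut out. By the second result, $2^M\le(CMS^2)^q$. This proves the claim.

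Now take $k=\lceil C\log N\rceil$, with $C$ so large that $\lfloor e^{k/100}\rfloor>N^{C_1}$. If $k>n$, the asserted lower bound is trivial, so assume $k\le n$.

Suppose every $J(B_\sigma)$ is within distance $m+1$ of a body of description size at most $N$. By Lemma 4, such a body has an affine preimage $L_\sigma\subset\mathbb R^k$ with
$$B_\sigma\subset L_\sigma\subset4B_\sigma.$$
Summing the squares of the defining equations shows that $L_\sigma\in\mathcal D$. By (10), $\theta_i\in L_\sigma$ exactly when $i\in\sigma$. This contradicts the claim.

Hence some $J(B_\sigma)$ is at distance greater than $m+1\ge cn/\log N$ from every body of description size at most $N$.

For the last assertion of the theorem, apply this bound with $N$ or $N^2$. The matching upper bounds follow from Theorem 1, because a polytope with $N$ vertices has linear and semidefinite lifts of size $N$. ∎

### Proof of Theorem 3

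*Lower bound.* Choose $k$ so that $\kappa=\lfloor d/(2R)\rfloor$. Then $m+1\ge2R$ and $k\asymp n/R$.

The body $J(\frac15B_2^k)$ contains a ball of $H$ of radius $1/(6d)$, centered at the point where all $y_j$ vanish and all $t_j,s_i$ are equal. The body $J(B_2^k)$ has diameter at most $3$. So we may identify $H$ with $\mathbb R^n$ in such a way that
$$B_2^n\subset J(B_\sigma)\subset18d\,B_2^n\qquad\text{for all }\sigma.$$

Take a covering family of size $\mathcal N_n(R)$. By John's theorem, we may assume that each member $L$ satisfies $B_2^n\subset L\subset nB_2^n$. For each $\sigma$ there are a member $L_\sigma$, a linear map $T_\sigma$ and vectors $z_\sigma,b_\sigma$ with
$$z_\sigma+J(B_\sigma)/R\subset b_\sigma+T_\sigma L_\sigma\subset J(B_\sigma).$$
These inclusions imply $\|T_\sigma\|\le18d$ and $\|T_\sigma^{-1}\|\le nR\le n^2$.

Suppose that $L_\sigma=L_{\sigma'}=L$ and $\|T_\sigma-T_{\sigma'}\|\le n^{-3}$. Then
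$$T_\sigma L\subset T_{\sigma'}L+n^{-2}B_2^n\subset2T_{\sigma'}L.$$
So $J(B_{\sigma'})$ contains a translate of $J(B_\sigma)/(2R)$. Lemma 4 gives $B_\sigma\subset2B_{\sigma'}$, and (10) gives $\sigma\subset\sigma'$. By symmetry, $\sigma=\sigma'$.

The matrices of norm at most $18d$ can be partitioned into $n^{Cn^2}$ sets of diameter at most $n^{-3}$. Therefore
$$2^M\le\mathcal N_n(R)\,n^{Cn^2}.$$
If $R\le cn/\log n$ with $c$ small enough, then $n^{Cn^2}\le2^{M/2}$. Hence $\log\log\mathcal N_n(R)\ge cn/R$.

*Upper bound.* Apply Proposition 7 with $\tau=48d/R$. Every convex body is within distance $1+R/4\le3R/4$ of a polytope $P$ with at most $N\le e^{Cn/R}$ vertices.

Normalize so that $B_2^n\subset P\subset nB_2^n$, and round the vertices to the lattice $\frac1{10n}\mathbb Z^n$. The support function changes by a factor in $[0.9,1.1]$, so the new polytope is within distance $4/3$ of $P$. The number of possible rounded polytopes is at most $(Cn^2)^{nN}\le\exp(e^{Cn/R})$. ∎

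## References

[Ba] A. Barvinok, *Thrifty approximations of convex bodies by polytopes*, Int. Math. Res. Not. 2014, 4341–4356.

[BCH] S. Brazitikos, G. Chasapis, L. Hioni, *Random approximation and the vertex index of convex bodies*, Arch. Math. 108 (2017).

[BE] S. Bubeck, R. Eldan, *The entropic barrier: exponential families, log-concave geometry, and self-concordance*, Math. Oper. Res. 44 (2019).

[BLM] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[BSS] J. Batson, D. Spielman, N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. 41 (2012).

[BV] A. Barvinok, E. Veomett, *The computational complexity of convex bodies*, Contemp. Math. 453 (2008).

[GJ] P. Goldberg, M. Jerrum, *Bounding the Vapnik–Chervonenkis dimension of concept classes parameterized by real numbers*, Machine Learning 18 (1995).

[H] H. Huang, *John's position is not good for approximation*, arXiv:1703.02173.

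[HR] H. Huang, M. Rudelson, *Hardness of approximation of centered convex bodies by polytopes*, arXiv:2602.23034.

[KPB] S. Karlin, F. Proschan, R. Barlow, *Moment inequalities of Pólya frequency functions*, Pacific J. Math. 11 (1961).

[LRT] A. Litvak, M. Rudelson, N. Tomczak-Jaegermann, *On approximation by projections of polytopes with few facets*, Israel J. Math. 203 (2014); arXiv:1209.6281.

[LV] L. Lovász, S. Vempala, *The geometry of logconcave functions and sampling algorithms*, Random Structures Algorithms 30 (2007).

[MNT] J. Matoušek, A. Nikolov, K. Talwar, *Factorization norms and hereditary discrepancy*, Int. Math. Res. Not. 2020.

[Na] M. Naszódi, *Approximating a convex body by a polytope using the epsilon-net theorem*, Discrete Comput. Geom. 61 (2019).

[Pi] G. Pisier, *On the metric entropy of the Banach–Mazur compactum*, Mathematika 61 (2015).

[PR] R. Pollack, M.-F. Roy, *On the number of cells defined by a set of polynomials*, C. R. Acad. Sci. Paris 316 (1993).

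[Re] J. Renegar, *On the computational complexity and geometry of the first-order theory of the reals, I–III*, J. Symbolic Comput. 13 (1992).

[Sz] S. Szarek, *Coarse approximation of convex bodies by polytopes and the complexity of Banach–Mazur compacta*, preprint, 2014; results as reported in [H] and [HR].

[Wa] H. Warren, *Lower bounds for approximation by nonlinear manifolds*, Trans. Amer. Math. Soc. 133 (1968).
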